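\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
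\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Un}{\mathrm U}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Dc}{D_{\mathrm{cris}}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\half}{\tfrac12}
\numberwithin{equation}{section}

\begin{document}

\title[Non-vanishing without self-duality]{Non-vanishing of central $L$-values in anticyclotomic families without self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a cohomological conjugate self-dual cusp form on $\GL_n$ over an imaginary quadratic field, with irreducible Galois representations and no self-twists. The failure of self-duality of a twist $\Pi\otimes\psi$ is measured by a Dirichlet character. When this character has even order, we prove that the central critical value of $\Pi\otimes\psi$ is non-zero for all but finitely many $\psi$ of bounded conductor. There is no restriction on $n$, on the weights or on the ramification. Characters of odd order are treated under a sign condition. The proof combines theta lifts over an abelian CM field, a twisting argument for Selmer groups, and $\ell$-adic interpolation at many primes $\ell$. We give applications to triple products and symmetric powers.
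\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $g$ and $h$ be modular forms and let $K$ be an imaginary quadratic field. Alonso, Omil-Pazos and Rivero \cite{AOR} compare two Euler systems attached to these data. One consists of Beilinson--Flach elements, which exist for arbitrary nebentypes. The other consists of diagonal classes, which move along the family of theta series $\theta_\psi$ of $K$ but need the triple $(\theta_\psi,g,h)$ to be self-dual. Their comparison, like the main conjecture divisibility of \cite{ACR}, is subject to a non-vanishing assumption.

The basic analytic question in this setting is whether the central values $L(\theta_\psi\otimes g\otimes h,\mathrm{centre})$ are generically non-zero as $\psi$ varies. It makes sense with or without self-duality, and in any degree. In degree one the model answer is Greenberg's finiteness theorem \cite{Gr}. In this paper we prove a theorem of that kind for $\GL_n$, for every $n$, in which the twists need not be self-dual.

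\subsection{The set-up}

Fix $K\subset\C$, with quadratic character $\varepsilon_K$ and complex conjugation $c$. Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_K)$ with $\Pi^c\simeq\Pi^\vee$. Its archimedean parameter is $\bigoplus_i(z/\bar z)^{a_i}$, with $a_1>\dots>a_n$ in $\frac{n-1}2+\Z$.

\begin{ass}\label{ass:irr}
The representation $\Pi$ is not isomorphic to a non-trivial twist of itself. For $p$ in a set of primes of density one, all $p$-adic Galois representations attached to $\Pi$ are irreducible.
\end{ass}

The irreducibility is expected always to hold. It is known if $\Pi$ is square-integrable at a finite place \cite{TY} or if $n\le6$ \cite{Xia}.

A unitary Hecke character $\psi$ of $K$ is \emph{critical} if $\psi_\infty(z)=(z/\bar z)^{k}$ with $k\in\frac n2+\Z$. The numbers $\lambda_i=a_i+k$ then lie in $\half+\Z$, so $s=\half$ is a critical point of $L(s,\Pi\otimes\psi)$. We say that $\psi$ is \emph{dominant} if $\lambda_n>0$. Put
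\[
\omega_\psi=\varepsilon_K^{\,n}\cdot\psi|_{\A_\Q^\times}.
\]
This is an even Dirichlet character. It is trivial exactly when $\Pi\otimes\psi$ is conjugate self-dual.

\begin{definition}
Let $\psi$ be critical and let $d$ be the order of $\omega_\psi$. We call $\psi$ \emph{admissible} in the following two cases:
\begin{itemize}
\item[-] $d$ is even;
\item[-] $d$ is odd, $n\not\equiv2\pmod 4$, and the conjugate self-dual representation $\Pi\otimes\psi\cdot(\omega_\psi^{(d-1)/2}\circ N_{K/\Q})$ has root number $+1$.
\end{itemize}
\end{definition}

\subsection{Central values and Selmer groups}

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass:irr} holds, and let $\mathfrak f$ be a non-zero ideal of $\cO_K$.
\begin{enumerate}[(i)]
\item We have $L(\half,\Pi\otimes\psi)\neq0$ for all but finitely many admissible $\psi$ of conductor dividing $\mathfrak f$.
\item Let $\ell$ be an odd prime split in $K$ and let $\omega$ be an even Dirichlet character. Then $L(\half,\Pi\otimes\psi)\ne0$ for all but finitely many admissible dominant $\psi$ with $\omega_\psi=\omega$ and conductor dividing $\mathfrak f\ell^\infty$.
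\end{enumerate}
\end{theorem}

In (i) the characters with $|k|\le T$ number $O(T)$, while the analytic conductors have size $T^{2n}$. We do not estimate any moments. Instead we pass to the compositum $F$ of $K$ and the real field cut out by $\omega_\psi$, where the twist becomes conjugate self-dual. The argument then has three parts.

\begin{enumerate}
\item[(a)] If the central value over $F$ vanishes, a theta lift to $\Un(n+1,1)$ is cuspidal. Deforming it gives a non-zero Selmer class (Theorem \ref{thm:converse}). A unit of $F$ could appear in place of this class. Brumer's theorem rules that out, since $F$ is abelian over $\Q$.
\item[(b)] One anticyclotomic twist of finite order kills the Selmer groups of all $d$ constituents over $K$ at once (Theorem \ref{thm:twist}). Together with (a), this gives one non-zero central value, with no control on its conductor.
\item[(c)] Non-vanishing of a complex number does not depend on a choice of prime, so it can be propagated along $\ell$-adic families for several $\ell$ in turn. This removes the ramification introduced in (b), and reaches all but finitely many characters (Proposition \ref{prop:spread}).
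\end{enumerate}

\begin{remark}
The theorem is ineffective. It says nothing about odd $d$ when the root number above is $-1$ or when $n\equiv2\pmod4$. It also does not prove the assumption made in \cite{AOR}, where $\psi$ is fixed and $g,h$ vary. We use the endoscopic classification of \cite{Mok,KMSW} for generic parameters, and so inherit its dependence on the stabilization of the twisted trace formula.
\end{remark}

\subsection{Modular forms}

In the following cases Assumption \ref{ass:irr} is known.

\begin{corollary}\label{cor:mf}
Fix $K$ and $\mathfrak f$.
\begin{enumerate}[(i)]
\item Let $g,h$ be non-CM newforms of weights $l>m\ge2$, of any levels and characters. Consider the Hecke characters $\psi$ of conductor dividing $\mathfrak f$ for which $\theta_\psi$ has weight $r\equiv l+m\pmod 2$ and $\chi_{\theta_\psi}\chi_g\chi_h$ has even order. For all but finitely many of them,
\[
L\Bigl(\theta_\psi\otimes g\otimes h,\frac{r+l+m-2}2\Bigr)\ne0 .
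\]
\item Let $E/\Q$ be a non-CM elliptic curve and let $n\ge1$. The central value of $L(\mathrm{Sym}^{n-1}E_{/K}\otimes\psi,s)$ is non-zero for all but finitely many admissible $\psi$ of conductor dividing $\mathfrak f$.
\end{enumerate}
\end{corollary}

\subsection{Related works}

\begin{itemize}
\item[(1)] {\bf Non-vanishing of twists.} For anticyclotomic families in degrees one and two, see Greenberg \cite{Gr}, Rohrlich \cite{Ro}, Cornut--Vatsal \cite{CV} and Hsieh \cite{Hs}. Luo \cite{Luo} and Radziwi\l\l--Yang \cite{RY} produce non-vanishing Dirichlet twists on $\GL_3$ and $\GL_4$. In higher rank, cyclotomic twists can be treated by interpolating a non-central critical value, as in \cite{DJR}. In our families every critical value is central.

\item[(2)] {\bf Selmer classes from non-tempered forms.} Part (a) follows the method of Bella\"iche--Chenevier \cite{BC1,BC2} and Skinner--Urban \cite{SU}. Hernandez \cite{He} used a coherent eigenvariety in this way for $\Un(2,1)$ over $\Q$. The control of monodromy in such arguments is studied by Mundy \cite{Mu}.

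\item[(3)] {\bf Twisting Selmer groups.} Mazur and Rubin \cite{MR} lower Selmer ranks by cyclic twists. Our auxiliary primes are like those of Kriz--Nordentoft \cite{KN}, and we patch as in \cite{CG,Sw}. The function $\hgt$ of \S\ref{sec:twist} is a Mazur--Tate pairing \cite{MT}. The proof that it is non-zero is akin to the Kummer theory of \cite{JR}.

\item[(4)] {\bf Interpolation of theta lifts.} Our measures come from Katz's theory \cite{Ka}. The Rallis inner product formula is related to $p$-adic $L$-functions in \cite{HLS}.
\end{itemize}

\section{Preliminaries}

In this section we fix notation and recall what we need about Galois representations and theta lifts. Until \S\ref{sec:proof} we fix an even Dirichlet character $\omega$ of order $d$, and assume that $d$ is even or $n\not\equiv2\pmod4$. Let $\Psi$ be the set of critical $\psi$ with $\omega_\psi=\omega$.

\subsection{Base change}

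Let $F^+$ be the real cyclic field cut out by $\omega$. Put $F=KF^+$ and $\omega_K=\omega\circ N_{K/\Q}$. The base change $\Pi_F$ is cuspidal, because $\Pi$ has no self-twists. For $\psi\in\Psi$, the character $\psi_F=\psi\circ N_{F/K}$ restricts to $\varepsilon_{F/F^+}^n$ on $\A_{F^+}^\times$, and
\begin{equation}\label{eq:fact}
L(s,\Pi_F\otimes\psi_F)=\prod_{i\in\Z/d\Z}L(s,\Pi\otimes\psi\omega_K^i).
\end{equation}
Since $\psi\psi^c=\omega_K$, conjugate duality exchanges the factors indexed by $i$ and $-1-i$. Hence $\psi$ is admissible if and only if the root number $\epsilon(\psi)$ of \eqref{eq:fact} is $+1$.

\begin{definition}
A character $\psi\in\Psi$ is \emph{good} if it is dominant and \eqref{eq:fact} is non-zero at $s=\half$.
\end{definition}

\subsection{Anticyclotomic characters}\label{subsec:ac}

Let $\Un_1$ be the norm one torus of $K$. For a character $\xi$ of $[\Un_1]=\Un_1(\Q)\backslash\Un_1(\A)$, write $\xi_\infty(z)=z^{\nu(\xi)}$ and $\tilde\xi(a)=\xi(a/\bar a)$. The characters $\tilde\xi$ act simply transitively on $\Psi$, and $\tilde\xi$ adds $\nu(\xi)$ to each $\lambda_i$. We call $\xi$ \emph{unramified} at a prime $q$ if it is trivial on the maximal compact subgroup of $\Un_1(\Q_q)$. For non-split $q$ this means $\xi_q=1$. Let $X$ be the group of everywhere unramified characters. It is finitely generated of rank one.

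Let $\ell$ be an odd split prime and let $\iota:\C\simeq\C_\ell$ be a field isomorphism. It identifies $\Un_1(\Q_\ell)$ with $\Q_\ell^\times$. The $\ell$-adic avatar of $\xi$ is
\[
\hat\xi(a)=\iota\bigl(\xi(a)a_\infty^{-\nu(\xi)}\bigr)\,a_\ell^{\nu(\xi)} .
\]
Let $\Gamma_\ell\simeq\Z_\ell$ be the unique $\Z_\ell$-quotient of $\Un_1(\Q)\backslash\Un_1(\A_f)$, and let $\Xi_\iota$ be the group of those $\xi$ for which $\hat\xi$ factors through $\Gamma_\ell$. Its elements are unramified away from $\ell$. The group $1+\ell\Z_\ell$ embeds in $\Gamma_\ell$ with finite index. Therefore:
\begin{itemize}
\item[-] every finite order character of $\Z_\ell^\times$ is the restriction of some $\xi\in\Xi_\iota$;
\item[-] there is a character $\xi_\iota\in\Xi_\iota\cap X$ with $\nu(\xi_\iota)=\ell-1$.
\end{itemize}

\subsection{Galois representations}\label{subsec:gal}

Let $p$ be a prime and fix $\overline\Q_p\simeq\C$. Let $L/\Q_p$ be a finite extension, enlarged when necessary, with ring of integers $\cO$. Uniformizers correspond to geometric Frobenius elements. Thus $L(1)$ corresponds to $|\cdot|$, has Hodge--Tate weight $-1$, and has crystalline eigenvalue $p^{-1}$.

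For $\psi\in\Psi$, let $V$ be the representation of $G_K$ attached to $\Pi\otimes\psi|\cdot|^{1/2}$. It satisfies local--global compatibility and is pure of weight $-1$ at all finite places \cite{Ca}. In particular $H^1(K_w,V)=0$ for $w\nmid p$, and likewise over $F$. Putting $V_i=V\otimes\omega_K^i$, we have
\[
V_i^*(1)\simeq V_{-1-i}^c,\qquad H^1(F,V)=\bigoplus_{i\in\Z/d\Z}H^1(K,V_i).
\]
If $p$ splits in $K$, we label its factors so that $V$ has Hodge--Tate weights $\lambda_i-\half$ at $\fp$ and $-\lambda_i-\half$ at $\bar\fp$. The following will be in force in \S\S\ref{sec:converse}--\ref{sec:twist}.

\begin{ass}\label{ass:p}\hfill
\begin{enumerate}[(i)]
\item The prime $p$ is odd and totally split in $F$, and $\Pi$ and $\psi$ are unramified above $p$.
\item The restriction of $V$ to $G_F$ is absolutely irreducible, and $\lambda_n\ge\frac32$.
\item The crystalline Frobenius $\varphi$ has a simple eigenvalue $\alpha$ on $D=\Dc(V|_{G_{K_\fp}})$.
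\item Some $s_0\in G_{K(\mu_{p^\infty})}$ has no root of unity among its eigenvalues on $V$.
\end{enumerate}
\end{ass}

Let $e_\alpha\in D$ be an eigenvector for $\alpha$. All eigenvalues of $\varphi$ on $D$ have complex absolute value $p^{-1/2}$. In view of the Hodge--Tate weights, the Bloch--Kato maps are isomorphisms
\[
\exp^*:H^1(K_\fp,V)\xrightarrow{\sim}D,\qquad \log:H^1(K_{\bar\fp},V)\xrightarrow{\sim}D^* .
\]
They carry the local Tate pairing to the natural one, up to sign. The same holds for each $V_i$, and at the primes $\fP\mid\fp$ and $\bar\fP\mid\bar\fp$ of $F$. The Bloch--Kato Selmer group $H^1_f(F,V)$ consists of the classes that are trivial at every $\fP\mid\fp$.

\subsection{Theta lifts}

Either $n$ is odd or $nd/2$ is even. So there is a totally definite Hermitian space $\sV$ of dimension $n$ over $F$ whose unitary group is quasi-split at all finite places. By \cite{Mok,KMSW}, $\Pi_F$ is the base change of a tempered automorphic representation $\pi$ of $\Un(\sV)$.

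Given $\psi\in\Psi$, we form theta lifts using $\psi_F^{-1}$ for both splitting characters and an additive character pulled back from $\Q$. Replacing $\psi$ by $\psi\tilde\xi$ amounts to twisting $\pi$ and its lifts by $\xi\circ N_{F/K}\circ\det$. Parameters of representations of unitary groups will always be normalized by twisting the base change by $\psi_F$.

\begin{proposition}\label{prop:theta}
Let $\psi\in\Psi$ be dominant. For each place $v$ of $F^+$ there is exactly one skew-Hermitian space $\sW_v$ of dimension $n$ to which $\pi_v$ has a non-zero lift $\theta(\pi_v)$. At the real places these spaces are definite of the same sign. They come from a global space $\sW$ if and only if $\epsilon(\psi)=+1$. In that case, let $\sW'$ be the sum of $\sW$ and a hyperbolic plane, and let $\sigma_v$ be the lift of $\pi_v$ to $\Un(\sW'_v)$.
\begin{enumerate}[(i)]
\item The global lift of $\pi$ to $\Un(\sW)$ is non-zero if and only if $\psi$ is good.
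\item If $\psi$ is not good, the global lift of $\pi$ to $\Un(\sW')$ is non-zero, cuspidal and isomorphic to $\sigma=\bigotimes_v\sigma_v$.
\item For finite $v$, the representation $\sigma_v$ embeds in $\psi_F^{-1}|\cdot|^{-1/2}\rtimes\theta(\pi_v)$. If $v=w\bar w$ splits, then $\sigma_v\otimes\psi_{F,w}$ is the irreducible induced representation $(\Pi_F\otimes\psi_F)_w\times1_{\GL_2}$.
\item For real $v$, the representation $\sigma_v$ is a holomorphic lowest weight module with parameter
\[
(\mu_1;\mu_2,\dots,\mu_{n+2})=(\half;-\half,\lambda_n,\dots,\lambda_1).
\]
Here $\mu_1$ belongs to the factor $\Un(1)$ of the maximal compact subgroup, and holomorphic discrete series are the parameters with $\mu_1<\mu_2<\dots<\mu_{n+2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first assertions are epsilon dichotomy \cite{HKS,GI,Pa}, together with the following description at real places \cite{KV}. Put $b_i=\lambda_i-n+i-\half\ge0$. In our normalization $\pi_v$ has highest weight $(b_i+\frac n2)_i$. It occurs in the Fock space of polynomials on $M_n(\C)$, in the component indexed by the partition $(b_i)$. The lowest $K$-type of $\sigma_v$ is $(b_1+\frac n2,\dots,b_n+\frac n2,\frac n2;-\frac n2)$. Adding $\rho_c-\rho_{nc}$ and reversing the order gives (iv).

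Both $\sW$ and $\sW'$ are in Weil's convergent range. By the Rallis inner product formula \cite{Li,Ya,GQT}, the norm of a lift is a product of local integrals and of the value of \eqref{eq:fact} at $\half$, respectively at $\frac32$. The local integrals are not identically zero when the local lift is non-zero. For this see \cite[\S11]{GQT} and \cite{Ya} at finite places; at real places $\Un(\sV_v)$ is compact. The value at $\frac32$ is non-zero. Rallis' tower property and Howe duality now give (i) and (ii). Part (iii) is contained in \cite[\S4]{AG} at non-split places and in \cite{Mi} at split places.
\end{proof}

\begin{remark}\label{rk:sign}
Suppose that $\xi$ is unramified at all non-split primes, and that $\psi$ and $\psi\tilde\xi$ are dominant. They have the same spaces $\sW_v$, so $\epsilon(\psi\tilde\xi)=\epsilon(\psi)$.
\end{remark}

\section{$\ell$-adic $L$-functions}

In this section we show that one good character produces many. Let $\ell$ and $\iota$ be as in \S\ref{subsec:ac}. Nothing is assumed about $\Pi$, $\psi$ or $\omega$ at $\ell$.

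\subsection{Theta measures}

Let $\mathbb W$ be a definite skew-Hermitian space over $K$. An orthogonal basis identifies it with $E\otimes_\Q K$, where $(E,Q)$ is a positive definite rational quadratic space and $K$ is a symplectic plane. The Weil representation acts on $\mathcal S(E\otimes\A)$, with theta functional $\Theta(\Phi)=\sum_{x\in E}\Phi(x)$. We use the following local models.
\begin{itemize}
\item[-] Let $\tau$ be the point of the upper half plane fixed by $\Un_1\subset\mathrm{SL}_2$. A homogeneous polynomial $P$ on $E\otimes\C$ stands for the Hermite function with leading term $P(x)e^{2\pi i\tau Q(x)}$. This is the Fock model. Up to a character, $\Un(\mathbb W)(\R)$ acts by linear substitutions on $E\otimes\C=\mathbb W\otimes_{K,j}\C$, for one of the two embeddings $j$.
\item[-] The two eigenlines of $K$ in $K\otimes\Q_\ell$ form a polarization, which differs from the rational one by some $g_\ell\in\mathrm{SL}_2(\Q_\ell)$. It gives a model $\mathcal S(E_\ell)$ with $E_\ell=\mathbb W\otimes_{K,\iota j}\Q_\ell$. Up to a character, $\Un(\mathbb W)(\Q_\ell)$ again acts by linear substitutions.
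\end{itemize}

\begin{lemma}\label{lem:katz}
There is a constant $\Omega\in\C_\ell^\times$ with the following property. Let $\Lambda\subset E_\ell$ be a lattice on which $Q$ is integral, and let $\Phi\in\mathcal S(E\otimes\A_f^{\ell})$. Then there is a bounded measure $\mu_\Phi$ on $\Lambda$ such that
\[
\int_\Lambda\iota(P)\,\iota(\phi)\,d\mu_\Phi=\Omega^{\deg P}\,\iota\bigl(\Theta(P\otimes\phi\otimes\Phi)\bigr)
\]
for all homogeneous $P$ and all locally constant $\phi$ on $\Lambda$. Its values lie in a finite-dimensional vector space over a complete discretely valued subfield of $\C_\ell$.
\end{lemma}

\begin{proof}
By linearity we may take $\Phi$ integer-valued. We may also assume that $\dim E$ is even, by adding a variable in which we use a fixed vector with non-zero theta value. For continuous $f$ on $\Lambda$, put
\[
\vartheta_f=\sum_{x\in E\cap\Lambda}f(x)\Phi(x)q^{Q(x)} .
\]
If $f$ is locally constant, this is a classical form of level $\Gamma(N)\cap\Gamma_1(\ell^m)$ for some $m$, with $N$ fixed and prime to $\ell$. By the $q$-expansion principle, $f\mapsto\vartheta_f$ is a measure with values in Katz's ring of $\ell$-adic modular functions. Evaluate it at the ordinary CM curve attached to $\tau$, trivialized by its decomposition into multiplicative and \'etale parts. This trivialization is the level structure $g_\ell$. (The other labelling of the eigenlines would contradict the invariance of $\Theta$ under $\Un_1(\Q)$.)

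It suffices to treat $P=Q^aP_0$ with $P_0$ harmonic, and with $P_0$ and $\phi$ algebraic. Then $\vartheta_{P_0\phi}$ is a classical form and $\vartheta_{P\phi}=(q\frac{d}{dq})^a\vartheta_{P_0\phi}$. On the other hand, $\Theta(P\otimes\phi\otimes\Phi)$ is the value at the same CM point of the $a$-th Maass--Shimura derivative of $\vartheta_{P_0\phi}$. By \cite[\S2.6]{Ka} the two values agree up to the ratio of the CM periods raised to the weight, which is $\half\dim E+\deg P$. We absorb the constant part of this factor into $\mu_\Phi$.
\end{proof}

\subsection{Interpolation of theta periods}

\begin{proposition}\label{prop:interp}
If $\psi$ is good, then all but finitely many dominant characters $\psi\tilde\xi$ with $\xi\in\Xi_\iota$ are good.
\end{proposition}

\begin{proof}
Regard $G=\Un(\sV)\times\Un(\sW)$ as a group over $\Q$. Regard $\mathbb W=\sV\otimes_F\sW\simeq M_n(F)$ as a definite space over $K$, by taking the trace of its form. Put
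\[
\Delta=N_{F/K}\circ\det:\mathbb W\to K,\qquad \delta(g_1,g_2)=N_{F/K}(\det g_1\det g_2)\in\Un_1 .
\]
Multiplication by $\Delta$ in the Fock model raises each $b_i$ by one, so linear substitution multiplies $\Delta$ by $\delta$. The same then holds on $E_\ell$.

By Proposition \ref{prop:theta}(i) there are a vector $P\otimes\phi\otimes\Phi$ and a form $f$ in the complex conjugate of $\pi\boxtimes\theta(\pi)$ such that
\[
\int_{[G]}\Theta\bigl(g(P\otimes\phi\otimes\Phi)\bigr)f(g)\,dg\ne0 .
\]
We may take $P$ in the component indexed by $(b_i)$ at every real place. Then $P$ is homogeneous and divisible by $\Delta^{b_n}$.

We may also take $\phi$ supported where $\Delta\neq0$. Indeed, the space of equivariant maps $\mathcal S(E_\ell)\to\pi_\ell\boxtimes\theta(\pi_\ell)$ is a line \cite{Mi}. As $\pi_\ell$ is tempered, it is spanned by the convergent Godement--Jacquet integral at $s=\half$. That integral is non-zero on functions supported on invertible matrices. After decomposing $\phi$ and translating by the centre, we may assume that its support lies in a lattice $\Lambda$ as in Lemma \ref{lem:katz}, and that $\Delta_0=\ell^{-m}\Delta$ is a unit on this support for some $m$.

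Let $\xi\in\Xi_\iota$ and $\nu=\nu(\xi)$. Dominance of $\psi\tilde\xi$ means $\nu\ge-b_n$. For such $\xi$ we can define
\[
I(\xi)=\int_{[G]}\Theta\bigl(g(P\Delta^\nu\otimes\phi\,\xi_\ell(\Delta_0)\otimes\Phi)\bigr)f(g)\,\xi^{-1}(\delta(g))\,dg .
\]
If $I(\xi)\ne0$, then $\psi\tilde\xi$ is good by Proposition \ref{prop:theta}(i).

The integrand is right invariant under a compact open subgroup $J\subset G(\A_f)$ that does not depend on $\xi$. By weak approximation, choose representatives $g_a$ of $G(\Q)\backslash G(\A_f)/J$ with trivial $\ell$-component. Integrating over $G(\R)$ gives
\[
I(\xi)=\sum_a\xi^{-1}(\delta(g_a))\,\Theta\bigl(P_a\Delta^\nu\otimes\phi\,\xi_\ell(\Delta_0)\otimes g_a\Phi\bigr).
\]
Here $P_a$ is a constant multiple of $\int_{G(\R)}f(g_ag_\infty)\,g_\infty P\,dg_\infty$, and it does not depend on $\xi$. By Lemma \ref{lem:katz}, $\iota(I(\xi))$ is a non-zero multiple of
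\[
\sum_a\hat\xi^{-1}(\delta(g_a))\int_\Lambda\iota(P_a)\,\iota(\phi)\,\hat\xi(\Delta_0)\,d\mu_{g_a\Phi}.
\]
This is the integral of $\hat\xi$ against a measure on $\Gamma_\ell$, and the measure is non-zero because $I(1)\neq0$. The coefficients of its power series are bounded and lie in a finite-dimensional space over a complete discretely valued field. So their largest absolute value is attained, and the series has finitely many zeros in the open unit disc.
\end{proof}

\subsection{Varying the prime}

\begin{lemma}\label{lem:gen}
The characters $\xi_\iota$, for varying $\ell$ and $\iota$, generate $X$.
\end{lemma}

\begin{proof}
The Pontryagin dual of $X$ is $(\Un_1(\R)\times\mathcal I)/\Un_1(\Q)$, where $\mathcal I$ is the group of fractional ideals of norm one. Since $X$ is finitely generated, it suffices to show that a torsion point $(z,\mathfrak b)$ killed by every $\xi_\iota$ is trivial.

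Write $z^m=\beta$ and $\mathfrak b^m=(\beta)$ with $\beta\in\Un_1(\Q)$. In particular $z$ is algebraic. If $\ell$ is prime to $\mathfrak b$, then $\hat\xi_\iota(z,\mathfrak b)=\iota(z)^{1-\ell}$. This is a principal unit, because $\Gamma_\ell$ is pro-$\ell$. So $\iota(z)$ reduces to an element of $\mathbb F_\ell$ for every $\iota$. Thus almost all degree one primes of $K$ split completely in $K(z)$, and Chebotarev's theorem gives $z\in K$. Hence $z\in\Un_1(\Q)$ and $\mathfrak b=(z)$.
\end{proof}

\begin{proposition}\label{prop:spread}
Let $\psi$ be good, and let $\xi$ be a character of $[\Un_1]$ ramified only at odd split primes. Then all but finitely many dominant characters in $\psi\tilde\xi\tilde X$ are good.
\end{proposition}

\begin{proof}
Modulo $X$ we can write $\xi=\xi_1\cdots\xi_r$ with $\xi_a\in\Xi_{\iota_a}$. Twist $\psi$ in turn by the characters $\xi_a\xi_{\iota_a}^{m_a}$, with each $m_a$ large. By Proposition \ref{prop:interp} we stay among good characters. So $\psi\tilde\xi\tilde X$ contains a good character.

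By Lemma \ref{lem:gen}, $X$ has generators $\chi_0,\dots,\chi_u$ of the form $\xi_\iota$. The quotient $X/\chi_0^\Z$ is finite. Twisting in turn by large powers of $\chi_1,\dots,\chi_u$, with exponents in prescribed residue classes, gives a good character in each coset of $\tilde\chi_0^\Z$. Apply Proposition \ref{prop:interp} once more to each of these cosets.
\end{proof}

\section{Families of Galois representations}\label{sec:converse}

In this section we turn a central zero into a Selmer class. We keep Assumption \ref{ass:p} and fix a prime $\fP_1\mid\fp$ of $F$.

\begin{theorem}\label{thm:converse}
Suppose that $\epsilon(\psi)=+1$ and $L(\half,\Pi_F\otimes\psi_F)=0$. Then there is a non-zero class $x\in H^1_f(F,V)$ with $\langle\log_{\bar\fP_1}x,e_\alpha\rangle=0$.
\end{theorem}

\subsection{Deforming the theta lift}

Let $S$ be a finite set of rational primes containing $p$, outside which $F$, $\psi$ and $\sigma$ are unramified. For each prime $w\nmid p$ of $F$ above $S$, fix a geometric Frobenius lift $\Phi_w$. Put
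\[
(\kappa_1,\dots,\kappa_{n+2})=(0,-1,\lambda_n-\half,\dots,\lambda_1-\half).
\]
For each $\fP\mid\fp$, choose an ordering $(\varphi_{\fP,i})_i$ of the crystalline eigenvalues of $L\oplus L(1)\oplus V$ in which $1$ precedes $p^{-1}$.

\begin{proposition}\label{prop:family}
There exist a smooth connected affinoid curve $\mathrm{Sp}(A)$, a point $y_0$, an infinite set $Z$ of points accumulating at $y_0$, a continuous pseudocharacter $\mathcal T:G_{F,S}\to A$, a non-constant $t\in A$, and units $F_{\fP,i},u_w\in A^\times$ with the following properties.
\begin{enumerate}[(i)]
\item At $y_0$ we have $\mathcal T=\mathrm{tr}(L\oplus L(1)\oplus V)$, $t=0$, $u_w=1$ and $p^{\kappa_i}F_{\fP,i}=\varphi_{\fP,i}$.
\item For $y\in Z$, the value $t(y)$ is a positive multiple of $p-1$. The pseudocharacter $\mathcal T_y$ is the trace of a semisimple representation $\rho_y$, pure of weight $-1$, with $\rho_y^c\simeq\rho_y^*(1)$.
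\item For $y\in Z$, the representation $\rho_y$ is crystalline at $\fP$, with Hodge--Tate weights $\kappa_i(y)=\kappa_i+(i-1)t(y)$ and eigenvalues $p^{\kappa_i(y)}F_{\fP,i}(y)$.
\item For $y\in Z$, the value $u_w(y)$ is an eigenvalue of $\Phi_w$ on the kernel of the monodromy operator $N$ in the Weil--Deligne representation of $\rho_y$ at $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend the cuspidal representation $\sigma$ of Proposition \ref{prop:theta} to the group of unitary similitudes with rational multiplier, keeping it algebraic and unramified at $p$. Its lowest weight vectors are holomorphic cusp forms on a PEL Shimura variety. The ordinary locus is dense, since $p$ is totally split.

The exponents of an induced representation are the shuffles of those of its factors. So, by Proposition \ref{prop:theta}(iii), each chosen ordering occurs on the Iwahori invariants of $\sigma$ at $p$.

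At the other places $v$ above $S$, take a small level subgroup with an Iwahori factorization for the parabolic subgroup with Levi factor $F_v^\times\times\Un(\sW_v)$. For $w\mid v$, let $U_w$ be the Hecke operator of the uniformizer of $F_w$ corresponding to $\Phi_w$. These operators commute. By Casselman's canonical lifting, the subspace on which they are invertible is the space of invariants in the Jacquet module. We scale $U_w$ so that an exponent $\chi$ gives the eigenvalue $(\chi\psi_F|\cdot|^{1/2})(\Phi_w)$. By Proposition \ref{prop:theta}(iii), $\sigma$ contains an eigenform with the chosen orderings and with $U_w=1$ for all $w$.

We now apply the main theorems of \cite{Br}, which extend \cite{AIP}. They state that the finite slope eigensystems on overconvergent cusp forms are the points of an eigenvariety which is equidimensional, locally finite over weight space and of the same dimension. Moreover, eigenforms of algebraic weight and small slope are classical. The weight of our form need not be that of a discrete series. The $U_w$ may be included in the Hecke algebra, since prime-to-$p$ correspondences preserve the strict neighbourhoods, the modular sheaves and cuspidality.

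Restrict the eigenvariety to the line of parameters $\mu_i+(i-1)t$, with the same $t$ at all real places. Normalize a component through our point and take a small affinoid neighbourhood of a point $y_0$ above it. The slopes are bounded there. So the points at which $t$ is a large multiple of $p-1$ come from cuspidal representations $\sigma_y$ in the holomorphic discrete series. These points form $Z$.

The gaps in the archimedean parameter of $\sigma_y$ exceed one, so its Arthur parameter is generic. By \cite{KMSW,Ca}, $\sigma_y$ is tempered everywhere and has a Galois representation $\rho_y$ satisfying local--global compatibility. This gives (ii) and (iii), with $F_{\fP,i}$ obtained from the normalized Hecke operators at $p$. The traces interpolate to $\mathcal T$, as in \cite[\S7.5]{BC2}. The formula relating these operators to Satake parameters is the same in every algebraic weight, which gives (i).

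Finally, an exponent $\chi$ of $F_w^\times$ in the Jacquet module of a tempered representation has the form $\chi_0|\cdot|^a$, where $\chi_0\boxtimes S_{2a+1}$ is a summand of its parameter. See \cite{Ze} for split places, and \cite{Moe} and \cite[\S5]{AG} otherwise. The character $\chi_0|\cdot|^a$ is the kernel of $N$ on that summand. This proves (iv).
\end{proof}

\subsection{An extension}

After a finite cover and shrinking, $\mathcal T$ is the trace of a sum $M=\bigoplus M_a$ of free $A$-modules with continuous Galois action, each absolutely irreducible over $\mathrm{Frac}(A)$; see \cite[\S7]{BC1}. We have $M_y\simeq\rho_y$ for all but finitely many $y\in Z$. A bar will denote the fibre at $y_0$.

Let $M_1$ be the summand for which $\bar M_1$ has the constituent $L$. The constituents of $\bar M$ are distinct, so Ribet's lattice argument applies (loc.\ cit.). It lets us choose $M_1$ so that $L$ is the only irreducible quotient of $\bar M_1$.

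The rank of $M_1$ is greater than one. Otherwise its fibres on $Z$ would be algebraic characters of weight $-1$. Its Sen weights at $\fP$ and $\bar\fP$ would then add up to $-1$ on all of $\mathrm{Sp}(A)$, which fails at $y_0$. So $\bar M$ has a quotient $\mathcal E$ which is a non-split extension of $L$ by either $L(1)$ or $V$.

\begin{lemma}\label{lem:kisin}
Let $B$ be $\bar M|_{G_{F_\fP}}$ or $\bar M^*(1)|_{G_{F_{\bar\fP}}}$. Then $\Fil^0\Dc(B)$ contains a $\varphi$-eigenvector with eigenvalue $\varphi_{\fP,1}$, and $\varphi_{\fP,1}\varphi_{\fP,2}$ is an eigenvalue on $\Dc(\wedge^2B)$.
\end{lemma}

\begin{proof}
We use Kisin's theorem \cite[Cor.~5.16]{Ki}, as in \cite[\S6]{BC1}. Consider a free family of representations of $G_{\Q_p}$ over $A$, and a unit $\Upsilon\in A^\times$. Suppose that at almost all $y\in Z$ the family is crystalline with eigenvalue $\Upsilon(y)$, with one Hodge--Tate weight $0$ and the others at least $t(y)-1$. The theorem says that $\Fil^0\Dc$ of the fibre at $y_0$ contains an eigenvector with eigenvalue $\Upsilon(y_0)$.

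Apply this to $M$ at $\fP$ and to $M^*(1)$ at $\bar\fP$, with $\Upsilon=F_{\fP,1}$. Then apply it to their exterior squares, twisted by the $(t-1)$-th power of the cyclotomic character, with $\Upsilon=F_{\fP,1}F_{\fP,2}$.
\end{proof}

We use only two choices of orderings:
\begin{itemize}
\item[(I)] the ordering begins with $1$ at every $\fP$;
\item[(II)] it begins with $\alpha,1$ at $\fP_1$, and with $1$ at every other $\fP$.
\end{itemize}
The eigenvalues of $L$, $V$ and $L(1)$ have absolute values $1$, $p^{-1/2}$ and $p^{-1}$. Together with left exactness of $\Dc$, this tells us in which subquotients the eigenvectors of Lemma \ref{lem:kisin} survive.

\begin{lemma}\label{lem:units}
In both cases $\mathcal E$ is an extension of $L$ by $V$.
\end{lemma}

\begin{proof}
Otherwise $\mathcal E$ is given by a non-zero Kummer class $u\in\cO_F[1/S]^\times\otimes L$.

Let $w\nmid p$ lie above $S$. By Grothendieck's monodromy theorem in families \cite[\S7.8]{BC2}, the operators $N$ and $\Phi_w$ are defined on $M$. The common kernel of $N$ and $\Phi_w-u_w$ is non-zero at almost all points of $Z$, hence also at $y_0$. By purity, $\Phi_w$ does not have the eigenvalue $1$ on the kernel of $N$ in $V$ or in $L(1)$. So this common kernel maps onto the quotient $L$. Therefore $N=0$ on $\mathcal E$, and $u$ has valuation zero at $w$.

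Suppose that the ordering at $\fP$ begins with $1$. By Lemma \ref{lem:kisin}, $\Fil^0\Dc(\mathcal E)$ contains a $\varphi$-fixed vector lifting a generator of $L$. So $\mathcal E$ splits at $\fP$. The same argument for $\mathcal E^*(1)\subset\bar M^*(1)$ shows that it splits at $\bar\fP$.

Suppose that the ordering begins with $\alpha,1$. The representation $\wedge^2\bar M$ has a filtration with quotients $\wedge^2V$, $V\otimes\mathcal E$ and $\wedge^2\mathcal E$. The eigenvalue $\alpha$ can only occur on $\Dc(V\otimes\mathcal E)=D\otimes\Dc(\mathcal E)$. This forces $1$ to be an eigenvalue on $\Dc(\mathcal E)$, so $\mathcal E$ is crystalline at $\fP_1$. Likewise it is crystalline at $\bar\fP_1$.

Hence $u\in\cO_F^\times\otimes L=\cO_{F^+}^\times\otimes L$, and its $p$-adic logarithm vanishes at all embeddings of $F^+$ except possibly one. Units have norm $\pm1$, so it vanishes at the remaining embedding too. Leopoldt's conjecture holds for the abelian field $F^+$ \cite{Bru}. Thus $u=0$, a contradiction.
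\end{proof}

\subsection{Proof of Theorem \ref{thm:converse}}

The two choices of orderings give non-zero classes $x_{\rm I},x_{\rm II}\in H^1(F,V)$. As in the last proof, $\mathcal E$ splits at each $\fP$ where the ordering begins with $1$. So $x_{\rm I}\in H^1_f(F,V)$, and $x_{\rm II}$ is trivial at every $\fP\ne\fP_1$ above $\fp$.

Consider case (II) at $\fP_1$. The kernel of $\wedge^2\bar M\to\wedge^2\mathcal E$ is $\mathcal E(1)$, and there is an exact sequence
\[
0\to\wedge^2V\to\wedge^2\mathcal E\to V\to0 .
\]
Neither $\mathcal E(1)$ nor $\wedge^2V$ has the eigenvalue $\alpha$. By Lemma \ref{lem:kisin}, $e_\alpha$ therefore lifts to $\Dc(\wedge^2\mathcal E)$. After tensoring with $B_{\rm dR}$, the connecting map sends $e_\alpha$ to $\pm(\exp^*x_{\rm II})\wedge e_\alpha$ times the logarithm of the cyclotomic character. Hence
\begin{equation}\label{eq:exp}
\exp^*_{\fP_1}x_{\rm II}\in L\,e_\alpha .
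\end{equation}

At $\bar\fP_1$, Lemma \ref{lem:kisin} gives an $\alpha$-eigenvector $\tilde e\in\Fil^0\Dc(\mathcal E^*(1))$ lifting $e_\alpha$. Up to sign, $\log x_{\rm II}$ is the difference between the $\varphi$-fixed lift and the $\Fil^0$-lift of $1$ to $\Dc(\mathcal E)$. The first pairs to zero with $\tilde e$ because $\alpha\ne p^{-1}$. The second does so because $\Fil^0\Dc(L(1))=0$. Hence
\[
\langle\log_{\bar\fP_1}x_{\rm II},e_\alpha\rangle=0 .
\]

If $\exp^*_{\fP_1}x_{\rm II}=0$, we take $x=x_{\rm II}$. Otherwise, consider $x_{\rm I}\cup x_{\rm II}^c\in H^2(F,L(1))$. Its local invariants vanish away from $\bar\fP_1$, so also at $\bar\fP_1$. By \eqref{eq:exp} this says that $\langle\log_{\bar\fP_1}x_{\rm I},e_\alpha\rangle=0$, and we take $x=x_{\rm I}$. \qed

\section{Families of Selmer groups}\label{sec:twist}

In this section we find a twist for which the class of Theorem \ref{thm:converse} cannot exist. We keep Assumption \ref{ass:p}.

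\subsection{Selmer conditions}

Let $\mathcal N$ be the group of finite order characters of $[\Un_1]$ whose components at $2$, at $p$ and at all non-split primes are trivial. For $i\in\Z/d\Z$, define $\cL_i\subset H^1(K_\fp,V)\oplus H^1(K_{\bar\fp},V)$ by
\[
\cL_i=\begin{cases}0\oplus H^1(K_{\bar\fp},V)&\text{if }2i+1\not\equiv0\pmod d,\\
0\oplus\{x:\langle\log x,e_\alpha\rangle=0\}&\text{if }2i+1\equiv0\pmod d.\end{cases}
\]
For $\eta\in\mathcal N$, let $\Sel_i(\eta)\subset H^1(K,V_i\otimes\tilde\eta)$ consist of the classes whose restriction at $p$ lies in $\cL_i$.

\begin{theorem}\label{thm:twist}
There is a character $\eta\in\mathcal N$ such that $\Sel_i(\eta)=0$ for all $i$.
\end{theorem}

Twisting by $\mathcal N$ preserves Assumption \ref{ass:p}. So we may suppose that $\eta=1$ minimizes $\sum_j\dim\Sel_j(\eta)$. Assume for a contradiction that $\Sel_i(1)$ contains a class $x\ne0$.

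By Poitou--Tate duality, the dual Selmer group in $H^1(K,V_i^*(1))$ has dimension
\[
\dim\Sel_i(1)+n-\dim\cL_i .
\]
So it contains a class $y\ne0$. If $2i+1\equiv0$, then $V_i^*(1)\simeq V_i^c$ and this dimension is at least two. In that case we take $y$ not proportional to $x^c$.

Let $S$ now be a finite set of rational primes containing $2$, $p$ and all primes ramified in $F$ or for $V$, such that $\cO_K[1/S]$ is principal. Choose stable lattices $T_j\subset V_j$. After scaling, represent $x$ and $y$ by cocycles on $G_{K,S}$ with values in $T_i$ and $T_i^*(1)$, which are coboundaries at the primes above $S\setminus\{p\}$. All local invariants of $x\cup y$ vanish. So, after scaling again,
\[
x\cup y=\partial z
\]
for a continuous cochain $z:G_{K,S}\to\cO(1)$.

\subsection{A height function}

For $s\in G_{K,S}$ with $s-1$ invertible on $V_i$, put
\[
\hgt(s)=z(s)-\bigl\langle(s-1)^{-1}x(s),\,y(s)\bigr\rangle\in L(1).
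\]
This is continuous in $s$. We write $s^c=csc$. Let $K_\infty$ be obtained from $K(\mu_{p^\infty})$ by adjoining all $p$-power roots of $\cO_K[1/S]^\times$.

\begin{lemma}\label{lem:height}
There is an element $s_\infty\in G_{K,S}$ which fixes $K_\infty$, has no root of unity among its eigenvalues on $V$, and satisfies $\hgt(s_\infty)\ne\pm\hgt(s_\infty^c)$.
\end{lemma}

\begin{proof}
Let $H\subset G_{K,S}$ be the kernel of the action on $L(1)\oplus\bigoplus_jV_j$. It is stable under $c$. The action is semisimple, so the Lie algebra $\mathfrak g$ of $G_{K,S}/H$ is reductive. It acts semisimply on $V_j$ and $V_j^c$, with no invariants. By Lazard's comparison with Lie algebra cohomology, restriction to $H$ is injective on $H^1(G_{K,S},V_j)$ and on $H^1(G_{K,S},V_j^c)$.

The $V_j$ are pairwise non-isomorphic, since $V|_{G_F}$ is irreducible. No $V_j$ is isomorphic to any $V_{j'}^c$, by their Hodge--Tate weights. With our choice of $y$, it follows that the image of the homomorphism
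\[
H\to V_i\oplus V_i^*(1)\oplus V_i^c\oplus V_i^*(1)^c,\qquad s\mapsto\bigl(x(s),y(s),x(s^c),y(s^c)\bigr)
\]
spans the target over $L$. For $s,s'\in H$ the relation $x\cup y=\partial z$ gives
\[
z([s,s'])=\langle x(s'),y(s)\rangle-\langle x(s),y(s')\rangle .
\]
Hence neither of the two bilinear forms $z([s,s'])\pm z([s,s']^c)$ on $H$ is zero. So there is a commutator $\gamma$ of elements of $H$ with $z(\gamma)\ne\pm z(\gamma^c)$. It fixes $K_\infty$, and $x$ and $y$ vanish on $\gamma$ and $\gamma^c$.

The group $\mathrm{Gal}(K_\infty/K(\mu_{p^\infty}))$ is abelian, and $G_K$ acts on it by the cyclotomic character. As $\mathfrak g$ is reductive, the fixed field of $H$ meets $K_\infty$ in a finite extension of $K(\mu_{p^\infty})$. So a positive power of $s_0$ is congruent modulo $H$ to an element $s_1$ fixing $K_\infty$. For $e\ge0$ we have
\[
\hgt(s_1\gamma^e)=\hgt(s_1)+e\,z(\gamma),\qquad \hgt((s_1\gamma^e)^c)=\hgt(s_1^c)+e\,z(\gamma^c).
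\]
Thus $s_\infty=s_1\gamma^e$ works for some $e\in\{0,1,2\}$.
\end{proof}

By Chebotarev's theorem, choose split primes $q_N=\fq_N\bar\fq_N$ outside $S$ whose Frobenius elements $\Fr_N$ at $\fq_N$ tend to $s_\infty$. We may assume that $q_N\equiv1\pmod{p^N}$ and that all $S$-units are $p^N$-th powers modulo $\fq_N$. Since $\cO_K[1/S]$ is principal, a surjection $(\cO_K/\fq_N)^\times\to\Z/p^N\Z$ extends to an id\`ele class character $\beta_N'$. It is unramified outside $\fq_N$ and trivial at the primes above $S$. Put
\[
\beta_N=\beta_N'-\beta_N'\circ c .
\]
For every $\zeta\in\mu_{p^N}$, the character $\zeta^{\beta_N}$ equals $\tilde\eta$ for some $\eta\in\mathcal N$.

\subsection{Patching}

Let $R=\cO[[Y]]$ and $R_N=R/((1+Y)^{p^N}-1)$. Let $G_K$ act on $R_N$ by $(1+Y)^{\beta_N}$. For each $j$, choose a free $\cO$-submodule $\cL_j^\circ\subset\bigoplus_{w\mid p}H^1(K_w,T_j)$ spanning $\cL_j$. After scaling $x$ and $z$, the restriction of $x$ at $p$ lies in $\cL_i^\circ$.

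\begin{lemma}\label{lem:patch}
After passing to a subsequence of the $N$, there is an integer $e\geq0$ with the following property. For every $m$ and all large $N$, there is a cochain $b:G_{K,S\cup\{q_N\}}\to T_i/p^m$ with
\[
\partial b=-p^e\beta_N\cup x,
\]
whose restriction at $p$ is a cocycle with class in the image of $\cL_i^\circ$.
\end{lemma}

\begin{proof}
As $\beta_N$ is trivial at $p$, we can form the Selmer complexes
\[
C_{j,N}=\mathrm{Cone}\Bigl(R\Gamma(G_{K,S\cup\{q_N\}},T_j\otimes R_N)\oplus(\cL_j^\circ\otimes R_N)[-1]\to\bigoplus_{w\mid p}R\Gamma(K_w,T_j)\otimes R_N\Bigr)[-1].
\]
They are perfect over $R_N$ and commute with base change. Specializing at $Y=\zeta-1$ and inverting $p$ gives a complex with $H^1=\Sel_j(\eta)$, where $\tilde\eta=\zeta^{\beta_N}$.

Only two primes of $K$ are added to $S$, so the minimal free models of the $C_{j,N}$ have bounded ranks. Pass to a subsequence on which these ranks are constant and the matrices of the differentials, lifted to the compact ring $R$, converge. We obtain complexes $C_j$ of finite free $R$-modules. Let $r_j$ be the $R$-rank of $H^1(C_j)$.

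At $Y=0$, adding $q_N$ changes the cohomology by groups killed by a power of $p$ independent of $N$. This is because $s_\infty$ and $s_\infty^c$ do not have the eigenvalue $1$ on $V_j(-1)$. So the non-zero elementary divisors of the differentials at $Y=0$ are bounded, and their ranks are preserved in the limit. Therefore
\[
r_j\le\dim H^1(C_j/Y)[1/p]=\dim\Sel_j(1).
\]

Next choose $\zeta\in\mu_{p^\infty}$ such that the differentials of all $C_j$ have their generic ranks at $Y=\zeta-1$. For large $N$, the differentials of $C_{j,N}$ have at least these ranks there. So $\dim\Sel_j(\eta)\le r_j$ for the corresponding $\eta$. Minimality now forces $r_j=\dim\Sel_j(1)$ for all $j$.

It follows that $H^2(C_i)$ has no torsion over the discrete valuation ring $R_{(Y)}$. So every cocycle of degree one in $(C_i/Y)[1/p]$ lifts modulo $Y^2$. Represent $x$ by cocycles in the $C_{i,N}/Y$, and pass to a subsequence on which they converge. For some $e$, the limit multiplied by $p^e$ lifts to a cocycle in $C_i/Y^2$. Hence $p^ex$ lifts to $H^1(C_{i,N}/(Y^2,p^m))$ for all large $N$. Write the lift as $p^ex+Yb$. The cocycle condition and the local condition are the stated properties of $b$.
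\end{proof}

\subsection{Proof of Theorem \ref{thm:twist}}

Write $\beta=\beta_N$. The cochain
\[
\varpi=b\cup y-p^e\beta\cup z
\]
is a $2$-cocycle with values in $(\cO/p^m)(1)$, so its local invariants add up to zero. At the primes above $S$ we have $\beta=0$ and $\varpi=b\cup y$. These primes contribute zero, since $y$ is locally trivial away from $p$ and orthogonal to $\cL_i^\circ$ at $p$.

At $\fq_N$ the cochains $x$, $y$ and $z$ are unramified. Multiplying them by suitable powers of $p$ independent of $N$, we may assume that $x$ and $y$ are coboundaries at $\fq_N$ and $\bar\fq_N$. At $\fq_N$ we then have $x=\partial a$ with $a=(\Fr_N-1)^{-1}x(\Fr_N)$. The cochain $b-p^e\beta\cup a$ is a local cocycle, and its product with $y$ is a coboundary. So $\varpi$ is locally cohomologous to
\[
-p^e\beta\cup(z-a\cup y).
\]
Here $z-a\cup y$ is an unramified cocycle with value $\hgt(\Fr_N)$ on Frobenius. By the formula for the tame symbol, the invariant at $\fq_N$ is $p^e\,\hgt(\Fr_N)$ times a unit, namely the value of $\beta$ on a generator of tame inertia. At $\bar\fq_N$ we get $p^e\,\hgt(\Fr_N^c)$ times the same unit up to sign, because $\beta\circ c=-\beta$. Hence
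\[
p^e\bigl(\hgt(\Fr_N)\pm\hgt(\Fr_N^c)\bigr)\equiv0\pmod{p^m}.
\]
Letting $N$ and then $m$ tend to infinity contradicts Lemma \ref{lem:height}. \qed

\section{The main theorem}\label{sec:proof}

We now combine the three parts and deduce the applications.

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proposition}\label{prop:coset}
Let $\psi$ be dominant and admissible. Then all but finitely many dominant characters in $\psi\tilde X$ are good.
\end{proposition}

\begin{proof}
The Galois representations of $\Pi$ have distinct Hodge--Tate weights. By Sen's theorem, some element of $G_F$ acts on one of them with distinct eigenvalues. By Chebotarev's theorem, $\Pi$ has distinct Satake parameters above a positive density of primes totally split in $F$. So Assumption \ref{ass:irr} gives a prime $p$ satisfying (i) and (iii) of Assumption \ref{ass:p}, with $V$ irreducible. As $V$ has no self-twist and $F/K$ is cyclic, $V|_{G_F}$ is irreducible.

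Take $\xi\in X$ with $\nu(\xi)>0$. The $p$-adic character attached to $\tilde\xi$ takes a value of infinite order on some $s_0\in G_{K(\mu_{p^\infty})}$. After replacing $\psi$ by $\psi\tilde\xi^m$ with $m$ large, all of Assumption \ref{ass:p} holds.

Let $\eta$ be given by Theorem \ref{thm:twist}. By Remark \ref{rk:sign}, $\epsilon(\psi\tilde\eta)=+1$. Suppose that $\psi\tilde\eta$ is not good. Then Theorem \ref{thm:converse} gives a non-zero class
\[
x\in H^1_f(F,V\otimes\tilde\eta)=\bigoplus_iH^1_f(K,V_i\otimes\tilde\eta)
\]
with $\langle\log_{\bar\fP_1}x,e_\alpha\rangle=0$. The summands with $2i+1\not\equiv0\pmod d$ equal $\Sel_i(\eta)$, so they vanish. If $d$ is even, this is already a contradiction. If $d$ is odd, $x$ lies in the one remaining summand, and the condition on its logarithm puts it in $\Sel_i(\eta)=0$.

So $\psi\tilde\eta$ is good. Now apply Proposition \ref{prop:spread} to this character and to $\eta^{-1}$.
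\end{proof}

The critical characters of conductor dividing $\mathfrak f$ form finitely many cosets of $\tilde X$. Proposition \ref{prop:coset} and \eqref{eq:fact} therefore prove (i) for dominant characters. For all but finitely many of the others, $\psi^c$ is dominant relative to $\Pi^c$. Since $L(s,\Pi^c\otimes\psi^c)=L(s,\Pi\otimes\psi)$, part (i) follows.

The characters in (ii) lie in finitely many cosets of $\tilde\Xi_\iota$, for any fixed $\iota:\C\simeq\C_\ell$. Suppose that such a coset contains an admissible dominant $\psi$. Then $\psi\tilde\xi_\iota^m$ is good for large $m$, by Proposition \ref{prop:coset}. Proposition \ref{prop:interp} now gives (ii). \qed

\subsection{Proof of Corollary \ref{cor:mf}}

For (i), the product $\pi_g\boxtimes\pi_h$ is automorphic on $\GL_4$ \cite{Ra}. For every $p$, the connected monodromy groups of $V_g$ and $V_h$ contain $\mathrm{SL}_2$ \cite{Ri}. Their adjoint representations have different Hodge--Tate weights. By Goursat's lemma, $V_g\otimes V_h$ is irreducible on every open subgroup. So the base change of $\pi_g\boxtimes\pi_h$ to $K$ is cuspidal and has no self-twists.

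Let $\Pi$ be its twist by a unitary Hecke character $\chi$ of $K$ with $\chi|_{\A_\Q^\times}=\varepsilon_K(\chi_g\chi_h)^{-1}$. Then $\Pi$ is conjugate self-dual and algebraic. It is regular because $l>m\ge2$, and it satisfies Assumption \ref{ass:irr}. In the unitary normalization, the triple product $L$-function is $L(s,\Pi\otimes\psi\chi^{-1})$, and $\omega_{\psi\chi^{-1}}=\chi_{\theta_\psi}\chi_g\chi_h$. So Theorem \ref{thm:main} applies.

For (ii), $\mathrm{Sym}^{n-1}E$ is automorphic \cite{NT}. Its Galois representations are irreducible on every open subgroup, by Serre's open image theorem. We take for $\Pi$ its base change to $K$. \qed

\end{document}
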